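# Can sum-of-squares beat the square-root bound for cliques in random Cayley graphs?

Claude

*Autonomous unpublished manuscript*

**Abstract.** A dense random Cayley graph on $n$ vertices has cliques of only polylogarithmic size, but its eigenvalues certify a bound of only about $\sqrt n$. For Erdős–Rényi graphs, the sum-of-squares (SoS) hierarchy is known not to improve this exponent at any fixed degree. For random circulant graphs, the usual intermediate model between Erdős–Rényi and Paley graphs, this was known only at degree two. We prove that on every group of order $n$, the degree-$2d$ relaxation has value at least $\sqrt n\exp(-O(\sqrt{d\log n\log\log n}))$ with high probability. The exponent is therefore $1/2$ at every fixed degree, and the degree needed to lower it is $\log n$, up to $\log\log n$ factors. The main obstacle is that planting a clique in a Cayley graph visibly changes its low-degree statistics, even for cliques far smaller than $\sqrt n$. We hide the clique with noise drawn from a pseudo-distribution, which exists whenever certain cumulant matrices have small spectral norm.

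## 1. Introduction

Proving that a given graph has no large clique is a basic task in both combinatorics and average-case complexity. For dense graphs that look random, spectral methods give an upper bound near $\sqrt n$, far above the true value. It is natural to ask whether stronger semidefinite programs can do better, particularly when the graph has algebraic structure for them to exploit.

*The SoS relaxation.* A *pseudo-expectation of degree $2d$* is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $2d$ in Boolean variables ($x_u^2=x_u$), such that $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}f^2\ge0$ whenever $\deg f\le d$. Write $x_S=\prod_{u\in S}x_u$. The last condition says that the *moment matrix* $(\tilde{\mathbb E}x_{S\cup S'})_{|S|,|S'|\le d}$ is positive semidefinite (PSD). For a graph $\Gamma$, define

$$
\mathrm{SoS}_{2d}(\Gamma)=\max\Big\{\sum_u\tilde{\mathbb E}x_u:\ \tilde{\mathbb E}x_S=0\text{ for every non-clique }S\text{ with }|S|\le 2d\Big\}.\tag{1.1}
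$$

This value is nonincreasing in $d$ and is at least the clique number. For $d=1$ it is the Lovász number of the complement.

*Random Cayley model.* Let $G$ be a group of order $n$. Give each pair of distinct elements $u,v$ the *colour* $\{u^{-1}v,v^{-1}u\}$. The random Cayley graph $\Gamma_p(G)$ keeps each colour independently with probability $p$, and its edges are the pairs whose colour is kept. For $G=\mathbb Z_n$ this is the random circulant graph. Following work of Green [11], Conlon, Fox, Pham and Yepremyan [8] showed that for every $G$, the clique number of $\Gamma_{1/2}(G)$ is $O(\log n\log\log n)$ with high probability.

*Independent edges versus algebraic structure.* For $G(n,1/2)$, Barak, Hopkins, Kelner, Kothari, Moitra and Potechin [5] proved that (1.1) is at least $\sqrt n\exp(-O(\sqrt{d\log n}))$. At the other extreme is the Paley graph, a deterministic circulant. There Kunisky and Yu [15] proved a lower bound of order $n^{1/3}$ at degree four, and their experiments suggest that degree four might beat the exponent $1/2$.

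Random circulants have been proposed as a step between these two cases [2, 3]. Bandeira et al. [2] raised the question of how far the Erdős–Rényi theory carries over to them. They showed that the expected Lovász number lies between $\sqrt n$ and $O(\sqrt{n\log\log n})$, and sharp asymptotics appear in [7]. We know of no lower bound with exponent $1/2$ at any higher degree. Restricting a random circulant to a Sidon set and applying [5] gives only $n^{1/4-o(1)}$.

There is a concrete obstacle to using the method of [5], called pseudo-calibration. It needs a planted distribution whose low-degree moments are close to those of the random graph. Encode the connection set of $\Gamma_{1/2}(\mathbb Z_n)$ by signs $\sigma_s$. The statistic $\sum_{s,t}\sigma_s\sigma_t\sigma_{s+t}$ fluctuates on the scale $n$, whereas adding all differences of $k$ random points shifts its mean by order $k^3$. So the natural planted distribution fails this requirement once $k\gg n^{1/3}$.

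We show that SoS nevertheless gains nothing in the exponent, on any group.

### 1.1. Our results

Logarithms are natural, and $\Lambda=\log n$. The density $p$ is fixed. The phrase "$n$ is large" means that $n$ exceeds a threshold depending only on $p$.

**Theorem 1.1 (SoS value).** *There is an absolute constant $C$ with the following property. Let $p\in(0,1)$, let $G$ be a group of large order $n$, and let $d\ge1$. With probability at least $1-6/n$,*

$$
\sqrt n\,\exp\big(-C\sqrt{d\log n\log\log n}\big)\ \le\ \mathrm{SoS}_{2d}(\Gamma_p(G))\ \le\ \frac{C\sqrt{n\log n}}{1-p}.
$$

The upper bound is the standard spectral estimate. The lower bound has the form of the bound in [5], apart from the factor $\log\log n$, although the graph is now determined by fewer than $n$ independent bits. It is also nearly optimal in the degree.

**Corollary 1.2.** *Fix $\delta\in(0,1/2)$. With probability tending to one, the least $d$ for which $\mathrm{SoS}_{2d}(\Gamma_{1/2}(G))\le n^{1/2-\delta}$ is $\Omega(\delta^2\log n/\log\log n)$ and $O(\log n\log\log n)$.*

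*Proof.* For the lower bound, apply Theorem 1.1 with $d=\lfloor\delta^2\Lambda/(2C^2\log\Lambda)\rfloor$ and use monotonicity in $d$. The relaxation is exact once $d$ reaches the clique number [16], so the upper bound follows from [8]. ∎

Theorem 1.1 comes from a criterion that does not involve groups. For a random set $Z\subseteq[m]$, define its avoidance probabilities and their multiplicative cumulants by

$$
P(\alpha)=\Pr[Z\cap\alpha=\emptyset],\qquad c(\beta)=\sum_{\alpha\subseteq\beta}(-1)^{|\beta\setminus\alpha|}\log P(\alpha).\tag{1.2}
$$

Let $C_{ab}$ be the matrix with rows indexed by $a$-subsets $\gamma$, columns indexed by $b$-subsets $\gamma'$, and entries $(-1)^{|\gamma\cap\gamma'|}c(\gamma\cup\gamma')$. We write $\|\cdot\|$ for the spectral norm.

**Definition 1.3.** The random set $Z$ is *$(\eta,T)$-diffuse* if $P(\alpha)>0$ for all $|\alpha|\le2T$, and $\|C_{ab}\|\le\eta^{a+b}$ for all $1\le a,b\le T$.

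For $1\le d\le\Lambda$ we use the parameters

$$
\eta=\Lambda^{-8},\qquad t=\lceil 10d\Lambda/\log\Lambda\rceil,\qquad T=2t.\tag{1.3}
$$

When $n$ is large, $T\le\Lambda^2$.

**Theorem 1.4 (Criterion).** *Let $p\le1/2$, let $n$ be large, and let $1\le d\le\Lambda$. Colour the pairs of $[n]$ arbitrarily, and form $\Gamma$ by keeping each colour independently with probability $p$. Let $X\subseteq[n]$ be a random set, and let $Z$ be the set of colours of the pairs in $X$. If $Z$ is $(\eta,T)$-diffuse with the parameters (1.3), then for every $k>0$,*

$$
\Pr\big[\mathrm{SoS}_{2d}(\Gamma)<k/4\big]\le\frac1n+\frac{4\,\mathbb E(|X|-k)^2}{k^2}.
$$

The hypothesis concerns spectral norms only. The Frobenius norms of the same cumulants, which govern low-degree tests, may be very large. The next result is what makes spectral norms sufficient.

**Theorem 1.5 (Deconvolution).** *Let $Z$ be $(\eta,T)$-diffuse, where $T\ge1$ and $0<\eta\le1/(25T)$. Then*

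$$
\tilde{\mathbb E}_w\prod_{s\in\alpha}(1-w_s)=\frac{(1-\eta)^{|\alpha|}}{P(\alpha)},\qquad|\alpha|\le2T,\tag{1.4}
$$

*defines a pseudo-expectation of degree $2T$ in Boolean variables $w_1,\dots,w_m$.*

The union of $Z$ with this independent "noise" has exactly the moments of an $\eta$-random set, up to degree $2T$. Hiding a solution by matching moments is the idea of quiet planting; see, for example, [4]. The difference here is that the noise need not be an actual random set.

Finally, difference sets satisfy the criterion almost up to size $\sqrt n$.

**Theorem 1.6 (Difference sets).** *Let $G$ be a group of large order $n$. Let $X=\{\xi_1,\dots,\xi_k\}$, where $k\ge2$ and the $\xi_i$ are independent and uniform in $G$, and let $Z$ be the set of colours of the pairs in $X$. Suppose that $1\le T\le\Lambda^2$ and $\varepsilon:=k/\sqrt n\le e^{-10\sqrt\Lambda}$. Then $P(\alpha)>0$ for $|\alpha|\le2T$, and*

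$$
\|C_{ab}\|\le(40T^2)^{a+b}\,\varepsilon^{(\sqrt a+\sqrt b)/4}\qquad(1\le a,b\le T).
$$

Our argument uses the independence of the colours, and it does not settle the case of the Paley graph. It does show that a fixed-degree SoS proof of a power saving there would have to use a property that almost all circulant graphs lack.

*Organization.* Section 2 collects the tools. We prove Theorem 1.1 in Section 3, Theorem 1.4 in Section 4, Theorem 1.5 in Section 5, and Theorem 1.6 in Section 6. Section 7 contains one proof deferred from Section 2.

## 2. Preliminaries

We use two facts due to Schur. Entrywise products of PSD matrices are PSD, and hence so are their entrywise exponentials. Also, the spectral norm of a nonnegative matrix is at most the geometric mean of its largest row sum and its largest column sum.

The *rank* $\operatorname{rk}F$ of an edge set $F$ is the size of a spanning forest. A *block* is a single edge or the edge set of a 2-connected graph. Every other nonempty edge set splits into two nonempty parts that share at most one vertex.

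**Lemma 2.1.** *Let $E$ be a block on $v$ vertices. If $E=E_1\cup E_2$ with $E_1,E_2$ nonempty, then $\operatorname{rk}E_1+\operatorname{rk}E_2\ge v$.*

*Proof.* This is clear if either set equals $E$. Otherwise replace $E_2$ by $E\setminus E_1$. Any two edges of a 2-connected graph lie on a common cycle, so some cycle meets both parts. Extend its two pieces to spanning forests of $E_1$ and $E_2$. The union of these forests connects all $v$ vertices and contains a cycle, so it has at least $v$ edges. ∎

The next two lemmas are standard in the theory of cluster expansions.

**Lemma 2.2 (Penrose [19]).** *For a graph $H$, let $U(H)=\sum_F(-1)^{|F|}$, where $F$ ranges over the edge sets of connected spanning subgraphs. Then $|U(H)|$ is at most the number of spanning trees of $H$.*

**Lemma 2.3 (Kotecký–Preiss [13]; see [10, Chapter 5]).** *Give each $B\subseteq[k]$ with $|B|\ge2$ a real weight $q_B$, and assume that $\sum_{B\ni i}|q_B|e^{|B|}\le1$ for every $i$. For $V\subseteq[k]$, let $\Xi_V$ be the sum of $\prod q_B$ over all families of pairwise disjoint such subsets of $V$. Then*

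$$
\log\Xi_V=\sum_{u\ge1}\ \sum_{B_1,\dots,B_u\subseteq V}\phi(B_1,\dots,B_u)\prod_{h=1}^uq_{B_h},
$$

*and the absolute values of the terms sum to at most $k$. The coefficients $\phi$ depend on neither the weights nor $V$, and they vanish unless $B_1,\dots,B_u$ form a connected hypergraph.*

Now let $p\le1/2$ and $0<\eta\le p/2$. Let $Y\in\{0,1\}^m$ have independent Bernoulli$(p)$ coordinates. Obtain $y$ from $Y$ by retaining each $1$ independently with probability $\eta/p$. Then $y$ has independent Bernoulli$(\eta)$ coordinates. Put

$$
\hat y_s=\frac{y_s-\eta}{\sqrt{\eta(1-\eta)}},\qquad\hat Y_s=\frac{Y_s-p}{\sqrt{p(1-p)}},\qquad\rho=\sqrt{\frac{\eta(1-p)}{p(1-\eta)}}\le\sqrt{\frac\eta p}.
$$

The monomials $\hat y^\alpha$ are orthonormal, as are the monomials $\hat Y^\alpha$, and

$$
\mathbb E[\hat y^\alpha\mid Y]=\rho^{|\alpha|}\hat Y^\alpha.\tag{2.1}
$$

For a matrix-valued function $B(y)$, let $B^{=j}$ be its degree-$j$ part in the basis $\hat y^\alpha$. Set $|B|_q=(\mathbb E\|B(y)\|_F^q)^{1/q}$.

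**Lemma 2.4 ([18, Theorem 10.21]).** *We have $|B^{=j}|_4\le(\sqrt3\,\eta^{-1/4})^j\,|B^{=j}|_2$.*

The cited statement is for scalar functions. The matrix version follows by applying the triangle inequality in $L^2$ to the sum of the squared entries.

Our last tool says that a PSD-valued function, once smoothed by noise, has a square root concentrated on low degrees. Approximation by low-degree squares goes back to Lee, Raghavendra and Steurer [17]. Statements of the present kind for symmetric noise were proved by Kothari and Lin [14] and in [9]. We need a version for the one-sided noise above, and prove it in Section 7.

**Proposition 2.5 (Square roots).** *Let $0<\theta\le1$. Let $A(Y)$ be a PSD $N\times N$ matrix of trace at most one for each $Y$. There is a function $B(y)$, with values in rectangular matrices, such that $B(y)B(y)^\top=\mathbb E[A(Y)\mid y]$ and*

$$
|B^{=j}|_2^2\le(Nm^j)^\theta\Big(\frac{256\,\eta}{\theta p^2}\Big)^j\qquad\text{for all }j\ge0.
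$$

For a symmetric matrix $M$, write $\lambda_-(M)=\max\{0,-\lambda_{\min}(M)\}$.

**Corollary 2.6.** *Let $n$ be large, $m\le n^2$ and $\eta=\Lambda^{-8}$. Let $\mu(y)$ be a symmetric $N\times N$ matrix-valued function with $|\mu|_2\le N$. Assume that $\mathbb E[f^\top\mu f]\ge0$ for every vector-valued polynomial $f(y)$ of degree at most $t$. Then $M(Y)=\mathbb E[\mu(y)\mid Y]$ satisfies*

$$
\mathbb E\,\lambda_-(M(Y))\le12N^2\Lambda^{-t}.
$$

*Proof.* If $M(Y)$ is PSD, let $A(Y)=0$. Otherwise let $A(Y)$ be the projection onto a unit eigenvector for its least eigenvalue. Apply Proposition 2.5 with $\theta=1/\Lambda$, so that $m^\theta\le e^2$. By Lemma 2.4,

$$
|B^{=j}|_4\le\sqrt N\,\big(76\,\eta^{1/4}\sqrt\Lambda/p\big)^j\le\sqrt N\,\Lambda^{-j}.
$$

Write $B=B_0+B_1$, where $B_0$ contains the degrees up to $t$. Then $|B_0|_4\le2\sqrt N$ and $|B_1|_4\le2\sqrt N\Lambda^{-t}$. The hypothesis, applied to the columns of $B_0$, gives $\mathbb E\langle\mu,B_0B_0^\top\rangle\ge0$. Hence Hölder's inequality yields

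$$
\mathbb E\lambda_-(M)=-\mathbb E\langle\mu,BB^\top\rangle\le|\mu|_2\big(2|B_0|_4|B_1|_4+|B_1|_4^2\big)\le12N^2\Lambda^{-t}.\qquad∎
$$

## 3. Proof of Theorem 1.1 (SoS value)

We begin with the upper bound. Let $A_s$ be the adjacency matrix of colour $s$, so that $\|A_s\|\le2$. Let $Y_s$ indicate that $s$ is kept, and set

$$
W=\frac1{1-p}\sum_s(Y_s-p)A_s.
$$

There are fewer than $n$ colours. The matrix Hoeffding inequality [20] therefore gives $\Pr[\|W\|\ge\tau]\le2n\exp(-\tau^2(1-p)^2/(32n))$. So $\|W\|\le10\sqrt{n\Lambda}/(1-p)$ with probability at least $1-1/n$.

The matrix $W$ equals $1$ on edges and $0$ on the diagonal. Every feasible point of (1.1) thus satisfies

$$
\Big(\tilde{\mathbb E}\sum_ux_u\Big)^2\le\tilde{\mathbb E}\Big(\sum_ux_u\Big)^2=\tilde{\mathbb E}\,x^\top(I+W)x\le(1+\|W\|)\,\tilde{\mathbb E}\sum_ux_u,
$$

which proves the upper bound.

We turn to the lower bound. Adding edges cannot decrease (1.1), so we may assume $p\le1/2$. Put

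$$
k_0=\sqrt n\exp\big(-310\sqrt{d\Lambda\log\Lambda}\big).
$$

It suffices to show that the value is at least $k_0/8$. The value is always at least one, so we may assume $k_0\ge2$, which forces $d\le\Lambda$.

Take $k=\lfloor k_0\rfloor$, and let $X$ and $Z$ be as in Theorem 1.6. The parameters (1.3) satisfy $T\le22d\Lambda/\log\Lambda$ and $40T^2\le1/\eta$. In particular,

$$
\varepsilon\le\exp(-64\sqrt T\log\Lambda)=\eta^{8\sqrt T},
$$

so $\varepsilon^{\sqrt a/4}\le\eta^{2a}$ for all $a\le T$. Theorem 1.6 now shows that $Z$ is $(\eta,T)$-diffuse.

The difference $k-|X|$ is at most the number of pairs $i<j$ with $\xi_i=\xi_j$. These events are pairwise independent, and their expected number is at most $\varepsilon^2/2\le1$. Hence $\mathbb E(|X|-k)^2\le\varepsilon^2=k^2/n$. By Theorem 1.4, the value is at least $k/4\ge k_0/8$ with probability at least $1-5/n$. ∎

## 4. Proof of Theorem 1.4 (Criterion)

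The plan is as follows. Theorem 1.5 hides $Z$ inside a sparse set of colours $y$ with exactly the right low-degree moments. We regard the observed colours $Y$ as a random superset of $y$, and apply the pseudo-calibration formula of [5] to this model. Corollary 2.6 shows that the resulting moment matrix is almost PSD, and a small correction makes it feasible.

Let $m\le n^2$ be the number of colours. Let $N\le n^{2d}$ be the number of subsets of $[n]$ of size at most $d$.

*The joint functional.* Let $x$ and $z$ be the indicator vectors of $X$ and $Z$. Theorem 1.5 applies because $T\le\Lambda^2$. For a function $F(X,y)$ of degree at most $2T$ in $y$, define

$$
\mathcal E[F]=\mathbb E_X\,\tilde{\mathbb E}_w\,F(X,z\vee w).
$$

For fixed $X$, this substitution does not increase the degree. Hence $\mathcal E[F^2]\ge0$ whenever $F$ has degree at most $T$ in $y$.

Since $1-(z_s\vee w_s)=(1-z_s)(1-w_s)$, formula (1.4) gives $\mathcal E\prod_{s\in\alpha}(1-y_s)=(1-\eta)^{|\alpha|}$ for $|\alpha|\le2T$. The monomials $\hat y^\alpha$ with $|\alpha|\le T$ are therefore orthonormal under $\mathcal E$. By Bessel's inequality, every function $f(X)$ satisfies

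$$
\sum_{|\alpha|\le T}\mathcal E[f\hat y^\alpha]^2\le\mathbb Ef^2.\tag{4.1}
$$

Our candidate moments are

$$
\mathcal L_Y(S)=\sum_{|\alpha|\le T}\rho^{|\alpha|}\hat Y^\alpha\,\mathcal E[x_S\hat y^\alpha],\qquad|S|\le2d.\tag{4.2}
$$

*Normalization and value.* Orthonormality gives $\mathcal L_Y(\emptyset)=1$. Applying (4.1) to $f=|X|-k$, we get

$$
\mathbb E_Y\Big(\sum_u\mathcal L_Y(\{u\})-k\Big)^2\le\mathbb E(|X|-k)^2.\tag{4.3}
$$

*Approximate positivity.* Let $\mathbf v=(x_S)_{|S|\le d}$, and put

$$
\mu(y)=\sum_{|\alpha|\le T}\hat y^\alpha\,\mathcal E[\mathbf v\mathbf v^\top\hat y^\alpha].
$$

By (2.1), the moment matrix of $\mathcal L_Y$ is $M(Y)=\mathbb E[\mu(y)\mid Y]$. Applying (4.1) to each entry gives $|\mu|_2\le N$. If a vector-valued polynomial $f(y)$ has degree at most $t$, then $ff^\top$ has degree at most $T$, and so

$$
\mathbb E[f^\top\mu f]=\mathcal E[(\mathbf v^\top f)^2]\ge0.
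$$

Corollary 2.6 now yields $\mathbb E\lambda_-(M)\le12N^2\Lambda^{-t}$.

*The clique constraints.* Suppose that $S$ contains a pair of colour $s$. Then $x_S=1$ forces $z_s=1$. Thus, for $s\notin\alpha$ and $|\alpha|<T$,

$$
\mathcal E[x_S\hat y^{\alpha\cup\{s\}}]=\sqrt{(1-\eta)/\eta}\ \mathcal E[x_S\hat y^\alpha].
$$

When $Y_s=0$ we have $\rho\hat Y_s\sqrt{(1-\eta)/\eta}=-1$, so the terms $\alpha$ and $\alpha\cup\{s\}$ cancel in (4.2). Only the terms with $|\alpha|=T$ and $s\notin\alpha$ remain. By (4.1), their sum has second moment at most $\rho^{2T}$.

At most $2d^2$ colours occur in $S$, and therefore

$$
\mathbb E\big[\mathcal L_Y(S)^2\,\mathbf 1\{S\text{ is not a clique}\}\big]\le2d^2\rho^{2T}.
$$

Let $\mathcal L'_Y$ agree with $\mathcal L_Y$ on cliques and vanish elsewhere, and let $M'$ be its moment matrix. Then $\mathbb E\|M-M'\|_F\le2dN\rho^T$. Using $\rho\le1/\Lambda$ and $\Lambda^t\ge n^{10d}$, we obtain

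$$
\mathbb E\lambda_-(M')\le14N^2\Lambda^{-t}\le\frac1n\cdot\frac1{2^dN^2}.
$$

By Markov's inequality, $M'\succeq-2^{-d}N^{-2}I$ with probability at least $1-1/n$.

*Exact positivity.* Let $\mathcal L^0$ be the moment functional of a uniformly random clique of $\Gamma$ of size at most $d$, the empty clique included. Let $M^0$ be its moment matrix. In both $M'$ and $M^0$, the rows indexed by non-cliques vanish.

Consider $f=\sum_Sf_Sx_S$, where $S$ ranges over cliques of size at most $d$. Möbius inversion gives $f_S=\sum_{R\subseteq S}(-1)^{|S\setminus R|}f(\mathbf 1_R)$. By Cauchy–Schwarz,

$$
\sum_Sf_S^2\le2^dN\sum_Rf(\mathbf 1_R)^2\le2^dN^2\,\mathcal L^0(f^2),
$$

where $R$ ranges over the same cliques. So $M^0\succeq2^{-d}N^{-2}I$ on the coordinates indexed by cliques.

It follows that $(\mathcal L'_Y+\mathcal L^0)/2$ is feasible for (1.1) with probability at least $1-1/n$. Its value is at least $\frac12\sum_u\mathcal L_Y(\{u\})$. Chebyshev's inequality and (4.3) complete the proof. ∎

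## 5. Proof of Theorem 1.5 (Deconvolution)

We write the moment matrix as an entrywise product of PSD matrices. Diffuseness makes its entrywise logarithm almost PSD, and the Bernoulli factor in (1.4) absorbs the deficit.

Let $\nu(\alpha)$ denote the right-hand side of (1.4). Then $\nu(\emptyset)=1$, and we must show that $(\nu(\alpha\cup\alpha'))_{|\alpha|,|\alpha'|\le T}$ is PSD. Put $g(\alpha)=\log P(\alpha)=\sum_{\beta\subseteq\alpha}c(\beta)$ and $i=|\alpha\cap\alpha'|$. We have

$$
\nu(\alpha\cup\alpha')=\nu(\alpha)\nu(\alpha')\,(1-\eta)^{-i}\,e^{K(\alpha,\alpha')},\qquad K(\alpha,\alpha')=g(\alpha)+g(\alpha')-g(\alpha\cup\alpha').\tag{5.1}
$$

Expanding $\mathbf 1\{\beta\subseteq\alpha\cup\alpha'\}=\prod_{s\in\beta}(\mathbf 1_{s\in\alpha}+\mathbf 1_{s\in\alpha'}-\mathbf 1_{s\in\alpha}\mathbf 1_{s\in\alpha'})$ gives

$$
K(\alpha,\alpha')=-\sum_{\emptyset\ne\gamma\subseteq\alpha}\ \sum_{\emptyset\ne\gamma'\subseteq\alpha'}\mathbf C(\gamma,\gamma'),
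$$

where $\mathbf C=(C_{ab})_{1\le a,b\le T}$.

Let $\zeta=2\eta^2$, and let $\mathbf D$ be diagonal with entries $\zeta^{|\gamma|}$. The $(a,b)$ block of $\mathbf D^{-1/2}\mathbf C\mathbf D^{-1/2}$ has norm at most $2^{-(a+b)/2}$. The whole matrix therefore has norm at most $\sum_{a\ge1}2^{-a}=1$, so $\mathbf D-\mathbf C\succeq0$. Consequently

$$
K'(\alpha,\alpha'):=K(\alpha,\alpha')+(1+\zeta)^i-1=\sum_{\emptyset\ne\gamma\subseteq\alpha}\ \sum_{\emptyset\ne\gamma'\subseteq\alpha'}(\mathbf D-\mathbf C)(\gamma,\gamma')
$$

is a PSD matrix, and so is its entrywise exponential.

By (5.1), $\nu(\alpha\cup\alpha')=\nu(\alpha)\nu(\alpha')\,h(i)\,e^{K'(\alpha,\alpha')}$, where

$$
h(i)=(1-\eta)^{-i}\exp\big(1-(1+\zeta)^i\big)=e\sum_{l\ge0}\frac{(-1)^l}{l!}\,b_l^{\,i},\qquad b_l=\frac{(1+\zeta)^l}{1-\eta}.
$$

It remains to show that the matrix $h(|\alpha\cap\alpha'|)$ is PSD. The binomial theorem gives

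$$
h(i)=\sum_{j=0}^ih_j\binom ij,\qquad h_j=e\sum_{l\ge0}\frac{(-1)^l}{l!}(b_l-1)^j.
$$

Each matrix $\binom{|\alpha\cap\alpha'|}j$ is a Gram matrix, so it suffices to prove that $h_j\ge0$ for $j\le T$.

Put $\eta'=\eta/(1-\eta)$. Then

$$
1\le\frac{b_l-1}{\eta'}=1+\frac{(1+\zeta)^l-1}\eta\le(1+\zeta/\eta)^l.
$$

Also $(1+\zeta/\eta)^j\le e^{2\eta T}<1.1$. Hence

$$
\frac{h_j}{\eta'^{\,j}}\ge e\Big(e^{-1}-\sum_{l\ge0}\frac{1.1^l-1}{l!}\Big)=1-e\,(e^{1.1}-e)>0.\qquad∎
$$

## 6. Proof of Theorem 1.6 (Difference sets)

We expand $\log P(\alpha)$ into contributions from sets of sample points. There are at most $k^v$ sets of $v$ points, so we need a factor $n^{-v/2}$ from each. Connectedness alone gives $n^{-(v-1)/2}$, which is enough when $v$ is large. For small $v$, translation invariance cancels all terms except blocks, as in Mayer's virial expansion (see [12]). Lemma 2.1 then supplies the missing factor.

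Throughout, $|\alpha|\le2T$. A union bound gives $P(\alpha)\ge1-2T\varepsilon^2>0$. Fix $a,b\le T$, and put

$$
\sigma=\sqrt a+\sqrt b,\qquad\omega=\sqrt{2T/n},\qquad v_0=\Big\lceil\frac{2\Lambda}{\log(1/\varepsilon)}\Big\rceil,\qquad\kappa=16^{v_0}.
$$

The assumption on $\varepsilon$ gives $v_0\le1+\log(1/\varepsilon)/50$, so $\kappa\le16\varepsilon^{-1/10}$. Since $k\omega=\sqrt{2T}\,\varepsilon$, for large $n$ we have

$$
2\kappa k\omega\le\sqrt\varepsilon,\qquad\frac{2ek\omega}{\sqrt\varepsilon}\le\frac1{100},\qquad k\,\varepsilon^{v_0/4}\le1.\tag{6.1}
$$

The *label* of a pair $\{i,j\}\subseteq[k]$ is $\{\xi_i^{-1}\xi_j,\xi_j^{-1}\xi_i\}$. This is a colour unless $\xi_i=\xi_j$. Labels are invariant under left translation. Hence two edge sets that share at most one vertex have independent families of labels. In particular, the labels along a forest are independent, and each lies in a given set $\gamma$ with probability at most $2|\gamma|/n$.

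To handle products of probabilities, take independent copies of the sample, called *layers*. A *slot* is a pair $\{i,j\}$ in a specified layer. For a finite set $I$ of slots, let $\ell(I)$ be its set of labels, and let $\operatorname{rk}I$ be the sum of the ranks of its layers.

**Lemma 6.1.** *For sets of slots $I,J$, consider the matrix*

$$
W_{I,J}(\gamma,\gamma')=\Pr[\ell(I)=\gamma,\ \ell(J)=\gamma'],\qquad|\gamma|=a,\ |\gamma'|=b.
$$

*Then $\|W_{I,J}\|\le\omega^{\max\{\operatorname{rk}I+\operatorname{rk}J,\ \sigma\}}$.*

*Proof.* The sum of row $\gamma$ is at most $\Pr[\ell(I)\subseteq\gamma]\le\omega^{2\operatorname{rk}I}$, by considering a spanning forest in each layer. Likewise, column sums are at most $\omega^{2\operatorname{rk}J}$. So the norm is at most $\omega^{\operatorname{rk}I+\operatorname{rk}J}$.

An edge set of rank $r$ has at most $r^2$ edges, so $|I|\le(\operatorname{rk}I)^2$. The matrix is therefore zero unless $\operatorname{rk}I\ge\sqrt a$ and $\operatorname{rk}J\ge\sqrt b$. ∎

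For $V\subseteq[k]$, let $P_V(\alpha)$ be the probability that no pair inside $V$ has its label in $\alpha$. Define

$$
\psi_V(\alpha)=\sum_{V'\subseteq V}(-1)^{|V\setminus V'|}\log P_{V'}(\alpha),\qquad\text{so that}\qquad\log P(\alpha)=\sum_{|V|\ge2}\psi_V(\alpha).
$$

The matrix $C_{ab}$ depends linearly on $\log P$. We split it as $C_{ab}=C^{\rm small}+C^{\rm large}$, according to whether $|V|\le v_0$ or $|V|>v_0$.

*Small sets.* Let $|V|=v\le v_0$. For an edge set $F$, let $\pi_F(\alpha)$ be the probability that all its labels lie in $\alpha$. Thus $\pi_F(\alpha)\le(4T/n)^{\operatorname{rk}F}$.

An edge set of rank $r$ on $V$ is specified by a spanning forest and a subset of the at most $vr/2$ pairs inside its components. Hence

$$
\sum_{F:\ \operatorname{rk}F=r}3^{|F|}\le v^{2r}4^{vr/2}\le8^{vr}.\tag{6.2}
$$

In particular $\sum_{F\ne\emptyset}\pi_F(\alpha)<1$, by (6.1). For variables $\tau_e$ with $|\tau_e|\le1$, we therefore have the absolutely convergent expansion

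$$
\log\mathbb E\prod_{e\in\binom V2}\big(1+\tau_e\mathbf 1\{e\text{ has label in }\alpha\}\big)=\sum_{u\ge1}\frac{(-1)^{u-1}}u\sum_{F_1,\dots,F_u\ne\emptyset}\ \prod_{h=1}^u\tau^{F_h}\pi_{F_h}(\alpha).
$$

At $\tau_e=-1$, the terms for which $E=\bigcup_hF_h$ has vertex set exactly $V$ sum to $\psi_V(\alpha)$.

Suppose that $E$ is not a block, and split it into parts $E_1,E_2$ that share at most one vertex. After setting the variables outside $E$ to zero, the expectation factors over $E_1$ and $E_2$. Its logarithm then has no monomial involving both parts. So the terms with union $E$ sum to zero, and we may keep only the tuples whose union is a block on $V$.

Regard such a tuple as a set of slots $\mathbf F$, with $F_h$ in layer $h$. Then $\prod_h\pi_{F_h}(\alpha)=\Pr[\ell(\mathbf F)\subseteq\alpha]$. Its Möbius transform (1.2) at $\gamma\cup\gamma'$ is

$$
\Pr[\ell(\mathbf F)=\gamma\cup\gamma']\le\sum_{I\cup J=\mathbf F,\ I,J\ne\emptyset}W_{I,J}(\gamma,\gamma').
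$$

This sum has at most $3^{|\mathbf F|}$ terms. In each of them $\operatorname{rk}I+\operatorname{rk}J\ge\operatorname{rk}\mathbf F$. Merging the layers cannot increase rank, so Lemma 2.1 also gives $\operatorname{rk}I+\operatorname{rk}J\ge v$.

An integer $r$ has at most $2^r$ compositions. By (6.2), the sum of $3^{|\mathbf F|}$ over tuples of total rank $r$ is thus at most $\kappa^r$. By Lemma 6.1, the contribution of $V$ has norm at most

$$
\sum_{r\ge1}\kappa^r\omega^{\max\{r,v,\sigma\}}\le\sum_{r\ge1}2^{-r}(2\kappa\omega)^{\max\{r,v,\sigma\}}\le(2\kappa\omega)^{\max\{v,\sigma\}}.
$$

Summing over $V$ and using (6.1), we conclude that

$$
\|C^{\rm small}\|\le\sum_{v\ge2}\frac1{v!}(2\kappa k\omega)^{\max\{v,\sigma\}}\le\varepsilon^{\sigma/2}.\tag{6.3}
$$

*Large sets.* Let $H_B(\alpha)$ be the graph on $B$ formed by the pairs whose label lies in $\alpha$. Expand $P_V(\alpha)$ by inclusion–exclusion, and group the edges into connected components. This gives $P_V(\alpha)=\Xi_V$ with the weights $q_B=\mathbb E\,U(H_B(\alpha))$.

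By Lemma 2.2 and Cayley's formula,

$$
|q_B|\le|B|^{|B|-2}(4T/n)^{|B|-1}\le\bar q_B:=|B|^{|B|-2}\big(2e\omega/\sqrt\varepsilon\big)^{|B|-1}.
$$

By (6.1), $\sum_{B\ni i}\bar q_Be^{|B|}\le\sum_{v\ge2}e^{2v}100^{1-v}\le1$. So Lemma 2.3 applies to both $q$ and $\bar q$. It follows that $\psi_V(\alpha)$ is the sum of $\phi(B_1,\dots,B_u)\prod_hq_{B_h}$ over connected tuples with union $V$.

Fix such a tuple with $|V|>v_0$, and put $r=\sum_h(|B_h|-1)$. Connectedness gives $r\ge|V|-1\ge v_0$. Place the pairs of $B_h$ in layer $h$, which gives at most $r^2$ slots. Then $\prod_hq_{B_h}=\mathbb E\,\Phi(\alpha)$, where $\Phi(\alpha)=\prod_hU(H_{B_h}(\alpha))$ and each factor is computed in its own layer.

Fix the samples, and consider the Möbius transform of $\Phi$ at $\gamma\cup\gamma'$. It vanishes unless every element of $\gamma\cup\gamma'$ is the label of some slot. By Lemma 2.2, its absolute value is at most $2^{a+b}$ times the number of ways to choose a spanning tree of each $B_h$ with all labels in $\gamma\cup\gamma'$.

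Given such trees, put their edges with labels in $\gamma$ into $I$, and their other edges into $J$. Add to $I$ one slot for each label in $\gamma$, and add to $J$ one slot for each label in $\gamma'$. Then

$$
\ell(I)=\gamma,\qquad\ell(J)=\gamma',\qquad\operatorname{rk}I+\operatorname{rk}J\ge r.
$$

For fixed trees, the pair $(I,J)$ belongs to a family that does not depend on $\gamma$, $\gamma'$ or the samples. The size of this family is at most

$$
2^rr^{2(a+b)}\le(2e)^r(4T)^{2(a+b)},
$$

where we used $r^j\le j!\,e^r$.

Now take expectations and apply Lemma 6.1. Apart from its coefficient $\phi$, the tuple contributes a matrix of norm at most

$$
(32T^2)^{a+b}(2e)^r\,\omega^{\max\{r,\sigma\}}\prod_h|B_h|^{|B_h|-2}\le(32T^2)^{a+b}\,\varepsilon^{(v_0+\sigma)/4}\prod_h\bar q_{B_h}.
$$

The last step uses $\omega\le\sqrt\varepsilon$ and $\max\{r,\sigma\}\ge(v_0+\sigma)/2$. By Lemma 2.3, $\sum|\phi|\prod_h\bar q_{B_h}\le k$. Together with (6.1), this gives

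$$
\|C^{\rm large}\|\le(32T^2)^{a+b}\varepsilon^{\sigma/4}.\tag{6.4}
$$

Adding (6.3) and (6.4) proves the theorem. ∎

## 7. Deferred proof from Section 2 (Preliminaries)

We prove Proposition 2.5 one coordinate at a time, doubling the order of the matrix at each step while controlling a Schatten norm. This form of induction is familiar from matrix-valued hypercontractivity [1, 6]. Put

$$
\lambda=\theta p^2/256,\qquad r=\sqrt{\eta/\lambda}.
$$

**Lemma 7.1 (One coordinate).** *Let $m=1$, and let $A_0,A_1$ be PSD matrices of order $N$. There is a PSD matrix $A'$ of order $2N$ such that*

$$
\begin{pmatrix}I&r\hat yI\end{pmatrix}A'\begin{pmatrix}I\\r\hat yI\end{pmatrix}=\mathbb E[A_Y\mid y]\qquad\text{and}\qquad\operatorname{tr}(A')^{1+\theta}\le\mathbb E\operatorname{tr}A_Y^{1+\theta}.
$$

*Proof.* Let $\bar A=\mathbb EA_Y$ and $F_y=\mathbb E[A_Y\mid y]$. By restricting to the range of $\bar A$, we may assume that $\bar A$ is positive definite.

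Put $D=\sqrt{F_1}-\sqrt{F_0}$, and write $\sqrt{F_y}=R_0+\hat yR_1$. Then $R_1=\sqrt{\eta(1-\eta)}\,D$ and $R_0^2+R_1^2=\bar A$. Take

$$
A'=HH^\top,\qquad H=\begin{pmatrix}R_0\\R_1/r\end{pmatrix}.
$$

The required identity holds by construction. The nonzero eigenvalues of $A'$ are those of $H^\top H$, and $H^\top H\preceq\bar A+\lambda D^2$. So it suffices to prove

$$
\operatorname{tr}(\bar A+\lambda D^2)^{1+\theta}\le\mathbb E\operatorname{tr}A_Y^{1+\theta}.\tag{7.1}
$$

Let $\Delta=A_1-\bar A$ and $A(s)=\bar A+s\Delta$. Then $A_1=F_1=A(1)$, $A_0=A(-p/(1-p))$, and $F_0=A(-s_0)$ with $s_0=\eta/(1-\eta)$. Since $\eta\le p/2$ and $p\le1/2$,

$$
\tfrac12(1-|s|)\,\bar A\preceq A(s)\preceq\bar A/p\qquad(-s_0\le s\le1).\tag{7.2}
$$

For a positive definite matrix $A$ with eigenvalues $a_i$, define

$$
Q(A)=\sum_{i,j}(a_i+a_j)^{\theta-1}\Delta_{ij}^2=\big\langle\Delta,(A\otimes I+I\otimes A)^{\theta-1}\Delta\big\rangle,
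$$

where $\Delta$ is written in an eigenbasis of $A$. The function $x^{\theta-1}$ is operator decreasing, so $Q$ is decreasing in the PSD order. Also $Q(cA)=c^{\theta-1}Q(A)$. We compare both sides of (7.1) with $Q_0=Q(\bar A)$.

For the right-hand side, let $\varphi(s)=\operatorname{tr}A(s)^{1+\theta}$, a convex function. For $0\le s<1$, in an eigenbasis of $A(s)$,

$$
\varphi''(s)=(1+\theta)\sum_{i,j}\frac{a_i^\theta-a_j^\theta}{a_i-a_j}\Delta_{ij}^2\ge\theta\,Q(A(s))\ge\theta p\,Q_0,
$$

where the quotient is read as a derivative when $a_i=a_j$. Subtracting the tangent line of $\varphi$ at zero, we obtain

$$
\mathbb E\operatorname{tr}A_Y^{1+\theta}-\operatorname{tr}\bar A^{1+\theta}\ge p\int_0^1(1-s)\varphi''(s)\,ds\ge\tfrac12\theta p^2Q_0.\tag{7.3}
$$

For the left-hand side, let $D_s=\frac{d}{ds}\sqrt{A(s)}$ for $-s_0<s<1$. In an eigenbasis of $A(s)$ its entries are $\Delta_{ij}/(\sqrt{a_i}+\sqrt{a_j})$. Thus $\operatorname{tr}(A(s)^\theta D_s^2)\le Q(A(s))$. Put $c_s=(1-|s|)/2$. By (7.2) and the operator monotonicity of $x^\theta$,

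$$
\|\bar A^{\theta/2}D_s\|_F^2\le c_s^{-\theta}\,Q(A(s))\le Q_0/c_s.
$$

Now $D=\int_{-s_0}^1D_s\,ds$ and $\int_{-1}^1c_s^{-1/2}\,ds=4\sqrt2$. The triangle inequality therefore gives $\operatorname{tr}(\bar A^\theta D^2)\le32Q_0$.

Finally, $D^2\preceq2(F_0+F_1)\preceq4\bar A/p$, so $\bar A+\lambda D^2\preceq2\bar A$. By convexity and operator monotonicity,

$$
\operatorname{tr}(\bar A+\lambda D^2)^{1+\theta}-\operatorname{tr}\bar A^{1+\theta}\le(1+\theta)\lambda\operatorname{tr}\big((2\bar A)^\theta D^2\big)\le128\lambda Q_0=\tfrac12\theta p^2Q_0.
$$

Together with (7.3), this proves (7.1). ∎

*Proof of Proposition 2.5.* Apply Lemma 7.1 to the first coordinate, separately for each value of $(Y_2,\dots,Y_m)$. This produces a PSD-valued function of $(Y_2,\dots,Y_m)$ of order $2N$. Continue with the other coordinates in turn.

The pairs $(y_s,Y_s)$ are independent, and the identity in the lemma is linear. So we end with a single PSD matrix $\mathbf A$, with $N\times N$ blocks indexed by subsets of $[m]$, such that

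$$
\mathbb E[A(Y)\mid y]=\sum_{\alpha,\beta}r^{|\alpha|+|\beta|}\hat y^\alpha\hat y^\beta\mathbf A_{\alpha\beta},\qquad\operatorname{tr}\mathbf A^{1+\theta}\le\mathbb E\operatorname{tr}A(Y)^{1+\theta}\le1.
$$

Factor $\mathbf A_{\alpha\beta}=H_\alpha H_\beta^\top$, and set $B(y)=\sum_\alpha r^{|\alpha|}\hat y^\alpha H_\alpha$. Then $BB^\top=\mathbb E[A(Y)\mid y]$, and

$$
|B^{=j}|_2^2=r^{2j}\sum_{|\alpha|=j}\operatorname{tr}\mathbf A_{\alpha\alpha}.
$$

The last sum is the trace of a principal submatrix of $\mathbf A$ of order at most $Nm^j$. By Hölder's inequality for Schatten norms, it is at most $(Nm^j)^{\theta/(1+\theta)}\le(Nm^j)^\theta$. ∎
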